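\documentclass[12pt, reqno]{amsart}

\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{conjecture}[lemma]{Conjecture}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cp}{\mathbf{CP}^2}
\newcommand{\cpbar}{\overline{\mathbf{CP}}{}^2}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
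\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title[Schoen's conjecture on four manifolds]{Schoen's conjecture on singular metrics and exotic structures on four manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schoen conjectured that if a closed manifold has no metric of positive scalar curvature, then every uniformly Euclidean metric on it with nonnegative scalar curvature off a submanifold of codimension at least three is Ricci-flat there. In dimension $4$, the obstructions previously known for such metrics vanish on simply connected manifolds. We prove the conjecture for simply connected four manifolds up to homeomorphism, and for all oriented four manifolds up to stabilization by $S^2\times S^2$. We also prove it, with no change of smooth structure, for all symplectic four manifolds and all four manifolds with $b_2^+\geq 2$ and a non-zero Seiberg-Witten invariant. This resolves a case left open by Kazaras.
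\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article asks whether a closed $4$-manifold with no metric of positive scalar curvature (PSC) can acquire one when the metric is allowed to be singular along points and circles. We call a manifold PSC if it has a smooth PSC metric. The letter $M$ always denotes a closed connected smooth manifold.

A \emph{singular set} is a closed submanifold $S\subset M$ whose components have codimension at least $3$. An \emph{$L^\infty$-metric} on $(M,S)$, also called a uniformly Euclidean metric, is a smooth metric $g$ on $M\setminus S$ such that $\Lambda^{-1}g_0\leq g\leq \Lambda g_0$ for some smooth metric $g_0$ on $M$ and some constant $\Lambda$. No bound is imposed on the derivatives of $g$. The following conjecture of Schoen was recorded by Li and Mantoulidis \cite[Conjecture 1.5]{LM}.

\begin{conjecture}[Schoen]\label{conj}
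Suppose that $M$ is not PSC. If $g$ is an $L^\infty$-metric on $(M,S)$ with $R_g\geq 0$, then $\Ric_g=0$ on $M\setminus S$.
\end{conjecture}

\begin{remark}
The original statement also asks that $g$ extend smoothly over $S$. Taken literally this fails, because a flat metric can be pulled back by a bi-Lipschitz map, as Hein observed (see \cite{CFZ}). Whether a Ricci-flat $g$ extends after a change of atlas is a separate removable singularity problem, which we do not treat. Conjecture \ref{conj} is the form studied in \cite[Corollary A]{Kaz} and \cite[Theorem C]{CFZ}.
\end{remark}

Li and Mantoulidis proved the conjecture in dimension $3$. Cecchini, Frenck and Zeidler \cite{CFZ} disproved it in every dimension $n\geq 8$. They also proved it for finite $S$ when $M$ is spin and its Rosenberg index does not come from the trivial group. It holds for continuous metrics by work of Lee and Tam \cite{LT}, and for tori by work of Wang, Wang and Xie \cite{WWX}. See \cite{BZ,KWW} for related recent results. In dimension $4$ the main result to date is the following.

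\begin{theorem}[Kazaras {\cite[Theorem A]{Kaz}}]\label{thm:kaz}
If an oriented $4$-manifold $M$ carries an $L^\infty$-metric with $R_g>0$, then some closed oriented PSC $4$-manifold maps to $M$ with degree one.
\end{theorem}

This gives Conjecture \ref{conj} for enlargeable $4$-manifolds. It gives nothing for simply connected ones, since each of them receives a degree one map from a connected sum of copies of $\cp$ and $\cpbar$. Kazaras singles out the manifolds with non-zero Seiberg-Witten invariant, such as $K3\#\cpbar$, as lying beyond his method \cite[Section 1.1]{Kaz}.

\subsection{Singular metrics and exotic structures in dimension $4$}

We call $M$ \emph{singularly PSC} if it has an $L^\infty$-metric with $R_g>0$ for some singular set. Every simply connected $M$ of dimension at least $5$ is singularly PSC, with at most one singular point \cite{CFZ}. For instance $K3\times K3$ is, although its $\hat A$-genus is $4$. An obstruction on $K3$ itself must therefore use something special to dimension $4$.

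Even in dimension $4$, a singular point can hide some smooth topology. The next example is an analogue of the examples on exotic spheres in \cite{CFZ}.

\begin{example}[Invertible homotopy spheres]\label{ex:sphere}
Suppose that $\Sigma\#\Sigma'$ is diffeomorphic to $S^4$. We show that $\Sigma$ is singularly PSC.

The complement of an open ball in $\Sigma$ embeds as a domain $B\subset\RR^4$ with $0\in B^\circ$. Removing $B^\circ$ from an oriented chart of a manifold $X$ leaves $X\#\Sigma'$ minus an open ball. Taking $X=\Sigma$ leaves a standard ball. Give this ball a PSC metric that is a product with a round metric near $\partial B$, and continue the product metric to a two-sided collar of $\partial B$.

For the same reason, $A=B\setminus\lambda B^\circ$ is diffeomorphic to $S^3\times[0,1]$ when $\lambda>0$ is small. Near $\lambda\partial B$, take $\lambda^2$ times the push-forward of the product metric under dilation by $\lambda$. Any two round metrics on $S^3$ are joined by a path of round metrics \cite{Cerf}. Traversing such a path slowly, we extend the metrics given near $\partial A$ to a PSC metric on $A$. Now put $\lambda^{2j}$ times its push-forward on each $\lambda^jA$. The resulting metric is smooth and PSC on $\Sigma\setminus\{0\}$. It satisfies the same Euclidean bounds on every $\lambda^jA$, so it is an $L^\infty$-metric.
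\end{example}

Thus Conjecture \ref{conj} for all smooth $4$-manifolds would imply that every such $\Sigma$ is PSC. We know no route to that statement other than the smooth Schoenflies conjecture, and we do not prove Conjecture \ref{conj} in that generality.

Kumar and Sen \cite{KS} recently showed how to separate questions of this kind from the geometry. Rosenberg's $S^1$-stability conjecture and Gromov's width inequality are false in dimension $4$. They proved that both become true for simply connected manifolds up to homeomorphism, as a consequence of a statement about stabilizations by $S^2\times S^2$. We bring their approach to Schoen's conjecture. We then show that in this problem, unlike theirs, the Seiberg-Witten obstruction survives as well.

\subsection{Statements of main results}

Following \cite{KS}, a $4$-manifold is \emph{PSC up to homeomorphism} if it is homeomorphic to a PSC manifold. In all three theorems, $S$ is an arbitrary singular set.

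\begin{theorema}[Schoen's conjecture up to homeomorphism]\label{thmA}
Let $M^4$ be simply connected and not PSC up to homeomorphism. Then every $L^\infty$-metric on $(M,S)$ with $R_g\geq0$ is Ricci-flat on $M\setminus S$.
\end{theorema}

For the next result, the smooth structure stays fixed.

\begin{theorema}[Schoen's conjecture and Seiberg-Witten theory]\label{thmB}
Conjecture \ref{conj} holds for $M^4$ in each of the following cases.
\begin{enumerate}
\item $M$ is oriented, $b_2^+(M)\geq2$, and some Seiberg-Witten invariant of $M$ is non-zero.
\item $M$ admits a symplectic form.
\end{enumerate}
In particular, it holds for every compact K\"ahler surface.
\end{theorema}

Theorem \ref{thmA} will follow from a result with no condition on the fundamental group.

\begin{theorema}[Schoen's conjecture up to stabilization]\label{thmC}
Let $M^4$ be oriented, and suppose that none of the manifolds $M\#^k(S^2\times S^2)$, $k\geq0$, is PSC. Then every $L^\infty$-metric on $(M,S)$ with $R_g\geq0$ is Ricci-flat on $M\setminus S$.
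\end{theorema}

In other words, the PSC manifold in Theorem \ref{thm:kaz} can be taken to be $M\#^k(S^2\times S^2)$. The gain is mainly for manifolds with spin universal cover, where the Dirac obstructions are now retained. Since stabilization preserves spin structures and the signature, Lichnerowicz's theorem gives the following. Its analogue in dimension $8$ is false.

\begin{corollary}\label{cor:sig}
A singularly PSC spin $4$-manifold has $\hat A=0$, and hence signature zero.
\end{corollary}

\begin{example}
The manifold $K3\#\cpbar$ and the quintic surface in $\mathbf{CP}^3$ are PSC up to homeomorphism, but by Theorem \ref{thmB} they are not singularly PSC. So being singularly PSC depends on the smooth structure. The manifold $K3\#K3$ has vanishing Seiberg-Witten invariants, and it is covered by Theorem \ref{thmA}. As $L^\infty$-metrics lift to finite covers, no free quotient of these manifolds is singularly PSC either.
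\end{example}

\subsection{Idea of proof}

The scheme of \cite{KS} has two parts. A $\mu$-bubble supplies a PSC hypersurface. Surgery on a normal retraction then simplifies a $5$-dimensional cobordism until only its $2$-handles obstruct the transport of PSC, and these handles become copies of $S^2\times S^2$. In our problem the $\mu$-bubble has dimension $3$ and no cobordism is given, so the main task is to construct one.

First we send $S$ to infinity by a conformal change, as in \cite{LM,Kaz}. A logarithmic correction to the usual conformal factor makes the scalar curvature uniformly positive. A $\mu$-bubble $Y$ then splits $M$ as $\Omega\cup_YD$. Here $\Omega$ has a PSC metric that is a product near $Y$, and $D$ lies in a tubular neighbourhood of $S$. Kazaras obtains such a splitting with minimal hypersurfaces.

Next we replace $D$ by a PSC manifold $D'$. The fillings in \cite{Kaz} are only oriented, which is why the Dirac obstructions are lost there. We construct spin fillings. The only remaining obstruction to a normal cobordism from $M$ to $\Omega\cup_YD'$ is then the signature of $D\cup_Y-D'$, taken componentwise. We identify it, up to a factor, with the Dirac index of a spin orbifold with $b_2=0$. That index vanishes by the $10/8$-theorem of Fukumoto and Furuta \cite{FF}. The surgery argument of \cite{KS} now gives Theorems \ref{thmC} and \ref{thmA}.

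For Theorem \ref{thmB} we stretch the neck along $Y$. The spinor of a Seiberg-Witten solution decays away from $D$, while self-dual harmonic forms tend to zero near $D$. Pairing the curvature equation with such a form gives an identity, which a small perturbation violates.

The use of orbifold caps for PSC $3$-manifolds goes back to Bamler, Li and Mantoulidis \cite{BLM}. Chodosh, M\'aximo and Mukherjee \cite{CMM} combined $\mu$-bubbles with gauge theory to study open $4$-manifolds.

\subsection{Outline of paper}

Section \ref{sec:bubble} constructs the splitting. Section \ref{sec:surgery} builds the spin fillings and proves the stabilization result, Proposition \ref{prop:stable}. Section \ref{sec:sw} contains the neck stretching argument. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are deduced in Section \ref{sec:main}.

\section{Separating $\mu$-bubbles around the singular set}\label{sec:bubble}

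From now on $M$ is oriented and of dimension $4$. A closed tubular neighbourhood $U$ of a singular set is then a disjoint union of copies of $B^4$ and $S^1\times B^3$. We write $\Delta=\operatorname{div}\nabla$, so that
\[
R_{u^2g}=u^{-3}(-6\Delta_gu+R_gu).
\]
Mean curvature is the divergence of the outward unit normal $\nu$.

\begin{definition}
A metric is \emph{collared} if it is a product near the boundary. A \emph{PSC splitting} of $M$ is a decomposition $M=\Omega\cup_YD$ into compact domains with common smooth boundary $Y$, such that $\Omega$ has a collared PSC metric and $D\subset U^\circ$ for a tubular neighbourhood $U$ of some singular set. The pieces $\Omega$, $Y$ and $D$ may be disconnected.
\end{definition}

Since $H_2(U)=0$, the intersection form of $D$ is identically zero.

\subsection{Background}

We need two known results. The first is the basic fact about Gromov's $\mu$-bubbles \cite[Section 5]{Gro}. Proofs are in \cite{Zhu,CL}.

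\begin{lemma}[Existence and stability of $\mu$-bubbles]\label{lem:bubble}
Let $X=N^3\times[-1,1]$, with $N$ closed and oriented, carry a Riemannian metric. Let $h\in C^\infty(X^\circ)$ tend to $+\infty$ at $\partial_-X$ and to $-\infty$ at $\partial_+X$, and put $E_0=N\times[-1,0]$. Among sets $E$ of finite perimeter with $E\triangle E_0\Subset X^\circ$, the functional
\[
\mathcal A(E)=\mathcal H^3(\partial^*E\cap X^\circ)-\int_X(\chi_E-\chi_{E_0})h
\]
has a minimizer. Its boundary $Y$ in $X^\circ$ is a smooth closed hypersurface with $H=h$, and
\begin{equation}\label{eq:stab}
\int_Y 2|\nabla f|^2+R_Yf^2\ \geq\ \int_Y\big(R_X+h^2+2\partial_\nu h\big)f^2
\qquad\text{for all } f\in C^\infty(Y).
\end{equation}
\end{lemma}

\begin{lemma}[Akutagawa-Botvinnik {\cite[Corollary B]{AB}}]\label{lem:AB}
Let $\Omega$ be a compact oriented Riemannian $4$-manifold with boundary $Y$. Suppose that both quadratic forms
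\[
\int_Y8|\nabla f|^2+R_Yf^2
\qquad\text{and}\qquad
\mathcal E(f)=\int_\Omega\big(6|\nabla f|^2+Rf^2\big)+2\int_YHf^2
\]
have positive lowest eigenvalue. Then $\Omega$ has a collared PSC metric.
\end{lemma}

The two hypotheses say that the Yamabe constant of $Y$ and the relative Yamabe constant of $\Omega$ are positive. This formulation also appears in \cite[Section 2.2]{Kaz}.

\subsection{Conformal deformations}

The first lemma is standard (cf.\ \cite[Section 7]{LM}). We include the short proof.

\begin{lemma}\label{lem:perturb}
If $(M,S)$ has an $L^\infty$-metric $g$ with $R_g\geq0$ and $\Ric_g\not\equiv0$, then $M$ is singularly PSC.
\end{lemma}

\begin{proof}
It suffices to find an $L^\infty$-metric $g'$ and a function $P\in C_c^\infty(M\setminus S)$ with $P\leq R_{g'}$, such that $-6\Delta_{g'}+P$ has lowest eigenvalue $\lambda>0$ on $W^{1,2}(M)$. Indeed, the first eigenfunction $u$ is continuous and positive on $M$ by De Giorgi-Nash-Moser theory, and it is smooth off $S$. So $u^2g'$ is an $L^\infty$-metric with scalar curvature at least $\lambda u^{-2}$.

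If $R_g\not\equiv0$, take $g'=g$ and any $P\not\equiv0$ with $0\leq P\leq R_g$. If $R_g\equiv0$, choose $0\leq\phi\in C_c^\infty(M\setminus S)$ with $\phi\Ric_g\not\equiv0$. Put $g_t=g-t\phi\Ric_g$ and $P=R_{g_t}$. At $t=0$ the lowest eigenvalue is $0$ and is simple, with constant eigenfunction. Therefore
\[
\lambda'(0)=\frac1{\vol(g)}\int_M\frac{d}{dt}\Big|_{t=0}R_{g_t}=\frac1{\vol(g)}\int_M\phi\,|\Ric_g|^2>0,
\]
and we take $g'=g_t$ for small $t>0$.
\end{proof}

\begin{lemma}[Blowing up the singular set]\label{lem:blowup}
If $M$ is singularly PSC, then there is a non-empty singular set $S$ such that $M\setminus S$ has a complete metric with $R\geq1$.
\end{lemma}

\begin{proof}
Let $g$ be an $L^\infty$-metric on $(M,S)$ with $R_g>0$. Enlarging $S$, we may assume that it is a non-empty union of circles. Choose the background metric $g_0$ to be the flat product metric on $U=S\times B^3(r_0)$, where $r_0=e^{-4}$. Let $r$ be the radial coordinate of $B^3(r_0)$, and let $\ell(r)=\log(1/r)$. We write $a\asymp b$ if $a/b$ lies between two positive constants.

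Fix $P\in C^\infty_c(M\setminus S)$ with $0\leq P\leq R_g$ and $P\not\equiv0$. The operator $L=-6\Delta_g+P$ is uniformly elliptic in divergence form on $M$, with bounded measurable coefficients and positive lowest eigenvalue. Its Green's function therefore satisfies
\[
G(x,y)\asymp\dist_{g_0}(x,y)^{-2}.
\]
This is the estimate of Littman, Stampacchia and Weinberger \cite{LSW}. On a closed manifold it follows by integrating the heat kernel of $L$, which has two-sided Gaussian bounds for $t\leq1$ \cite{SC} and decays exponentially afterwards.

Let $w$ be a smooth positive function on $M\setminus S$ equal to $r^{-3}\ell^{-2}$ on $U$. It is integrable, because $\int_0^rs^{-1}\ell(s)^{-2}ds=1/\ell(r)$. Set
\[
u(x)=\int_MG(x,y)w(y)\,d\vol_g(y).
\]
On $M\setminus S$ this is a positive distributional solution of $Lu=w$, so it is smooth there.

We estimate $u$ at a point $x=(z,\xi)\in U$ with $|\xi|=r<r_0/2$. The complement of the component of $U$ containing $x$ contributes a bounded amount. On that component, the integral of $\dist_{g_0}(x,(z',\xi'))^{-2}$ over $z'$ is comparable to $|\xi-\xi'|^{-1}$. By Newton's formula for the potential of a radial density, the remaining contribution is comparable to
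\[
\frac1{4\pi}\int_{B^3(r_0)}\frac{w(\xi')}{|\xi-\xi'|}\,d\xi'
=\frac1{r\ell(r)}+\int_r^{r_0}\frac{ds}{s^2\ell(s)^2}.
\]
The derivative of $-s^{-1}\ell^{-2}$ is $s^{-2}\ell^{-2}(1-2/\ell)$, and $\ell\geq4$. So the last integral is at most $2/(r\ell(r)^2)$. Hence $u\asymp1/(r\ell)$ near $S$.

The metric $u^2g$ is complete, since $\int_0^{r_0}dr/(r\ell)=\infty$. Its scalar curvature is at least $wu^{-3}$. This function is positive, and near $S$ it is comparable to $\ell$. It thus has a positive lower bound, and rescaling finishes the proof.
\end{proof}

\subsection{Splitting along a $\mu$-bubble}

A $\mu$-bubble need not be mean convex, so we must control the boundary term in $\mathcal E$. A closely related statement, which exhausts a complete PSC manifold by domains admitting PSC metrics with minimal boundary, is due to Chen \cite[Proposition 1.11]{Chen}.

\begin{proposition}\label{prop:split}
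Let $S\subset M$ be a non-empty singular set such that $M\setminus S$ has a complete metric with $R\geq1$. Then $M$ has a PSC splitting.
\end{proposition}

\begin{proof}
Let $r$ be the radial coordinate on a tubular neighbourhood $U$ of $S$. By completeness, there is a band $X=\{r_1\leq r\leq r_2\}\subset U^\circ$ whose faces $\partial_-X=\{r=r_2\}$ and $\partial_+X=\{r=r_1\}$ are at distance greater than $8$. Smoothing a distance function gives $\rho:X\to[0,7]$ with $|\nabla\rho|\leq1$, $\rho^{-1}(0)=\partial_-X$ and $\rho^{-1}(7)=\partial_+X$. Put
\[
h=\frac{2\pi}7\cot\Big(\frac{\pi\rho}7\Big).
\]
Then $2|\nabla h|\leq h^2+4\pi^2/49$, so
\begin{equation}\label{eq:h}
R+h^2-2|\nabla h|\geq c:=1-\frac{4\pi^2}{49}>0.
\end{equation}
Let $E$ be the minimizer of Lemma \ref{lem:bubble}, taken as a closed domain, with boundary $Y$ in $X^\circ$. Set $\Omega=E\cup(M\setminus\{r\leq r_2\})$ and $D=\overline{M\setminus\Omega}\subset U^\circ$. By \eqref{eq:stab} and \eqref{eq:h}, the first form in Lemma \ref{lem:AB} is at least $c\int_Yf^2$. It remains to treat $\mathcal E$.

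Define $h_-=\max(-h,0)$ on $\Omega\cap X^\circ$, and $h_-=0$ on the rest of $\Omega$. This is a Lipschitz function whose support is a compact subset of $X^\circ$. It satisfies $R+h_-^2-2|\nabla h_-|\geq c$ almost everywhere.

Given $f\in C^\infty(\Omega)$, let $F=h_-f^2$. For almost every $t>0$, the set $E\setminus\{F>t\}$ is a competitor for $\mathcal A$. Comparing it with $E$ gives
\[
\mathcal H^3(Y\cap\{F>t\})\leq\mathcal H^3(\Omega^\circ\cap\{F=t\})+\int_{\{F>t\}}h.
\]
We integrate in $t$, and use the coarea formula and the identity $hF=-h_-^2f^2$. This yields
\[
\int_Yh_-f^2\leq\int_\Omega|\nabla h_-|f^2+2h_-|f||\nabla f|-h_-^2f^2.
\]
On $Y$ we have $H=h\geq-h_-$. Also $4h_-|f||\nabla f|\leq4|\nabla f|^2+h_-^2f^2$. Therefore
\[
\mathcal E(f)\geq\int_\Omega2|\nabla f|^2+\big(R+h_-^2-2|\nabla h_-|\big)f^2\geq c\int_\Omega f^2.
\]
Lemma \ref{lem:AB}, applied to each component, gives a collared PSC metric on $\Omega$.
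\end{proof}

\section{Spin fillings and surgery in dimension $4$}\label{sec:surgery}

This section proves Proposition \ref{prop:stable}, which turns a PSC splitting into a PSC metric on a stabilization. We use freely that PSC is preserved by surgeries of codimension at least $3$ \cite{GL,SY}.

\subsection{Preliminaries on spin orbifolds}

Our orbifolds are compact, oriented and $4$-dimensional, with finitely many singular points, all in the interior. Each singular point is modelled on $B^4/\Gamma$, where $\Gamma\subset SO(4)$ is finite and acts freely on $S^3$. Its \emph{link} is the round space form $S^3/\Gamma$. A spin structure on an orbifold is a spin structure on its regular part. On a link, it amounts to a lift of $\Gamma$ to $\Spin(4)$.

For a closed spin orbifold $O$, Kawasaki's theorem gives the index of the Dirac operator as
\begin{equation}\label{eq:index}
\ind(O)=-\frac18\Big(\sigma(O)+\sum_x\delta(x)\Big).
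\end{equation}
The sum runs over the singular points. The number $\delta(x)$ depends only on the link with its orientation and spin structure, and it changes sign with the orientation (see \cite{Kaw,Ue}). If $O$ is PSC, then $\ind(O)=0$ by the Lichnerowicz formula.

Suppose that two spin orbifolds have singular points whose links are identified by an orientation reversing isometry matching the spin structures. We can remove the two cones and glue, and we call the result a \emph{sum}. The index is additive under sums of closed orbifolds, by \eqref{eq:index} and the additivity of the signature. A sum of PSC orbifolds is PSC, with the metric changed only near the two points. This is because the connected sum construction of \cite{GL} is equivariant for $\Gamma$.

\begin{theorem}[Fukumoto-Furuta \cite{FF}, see also \cite{Ue}]\label{thm:FF}
Let $O$ be a closed connected spin orbifold with $b_1(O)=0$. Then either $\ind(O)=0$, or
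\[
1-b_2^-(O)\leq\ind(O)\leq b_2^+(O)-1.
\]
\end{theorem}

\begin{corollary}\label{cor:FF}
A closed connected spin orbifold with $b_2=0$ has index zero.
\end{corollary}

\begin{proof}
If $b_1>0$, perform a spin surgery on a circle in the regular part that is non-zero in rational homology. This lowers $b_1$ by one and raises the Euler characteristic by two. By rational Poincar\'e duality $b_2$ remains zero, so the index is unchanged by \eqref{eq:index}. We may thus assume $b_1=0$ and apply Theorem \ref{thm:FF}.
\end{proof}

\subsection{Capping off spherical space forms}

\begin{lemma}[Spin caps]\label{lem:cap}
Let $Q=S^3/\Gamma$, with $\Gamma\neq1$, have any orientation and any spin structure. There is a closed connected PSC spin orbifold with exactly one singular point, whose link is $Q$ with these structures.
\end{lemma}

\begin{proof}
We may reverse the orientation of the orbifold at the end, so we are free to conjugate $\Gamma$ in $O(4)$. We can therefore assume $\Gamma\subset U(2)$ \cite[Section 4]{Scott}. The orbifolds $Z_b$ and $Z$ below are quotients of the round $S^5$ by isometric actions with finite stabilizers. They have positive sectional curvature by O'Neill's formula.

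\smallskip
\emph{Case 1: $\Gamma$ is cyclic of order $p$.} We use induction on $p$. Let $\Gamma$ be generated by $\operatorname{diag}(\zeta,\zeta^q)$, where $\zeta=e^{2\pi i/p}$, $0<q<p$ and $\gcd(p,q)=1$. For $b\in\{q,q-p\}$, let $Z_b$ be the quotient of $S^5\subset\CC^3$ by the circle action with weights $(w_1,w_2,w_3)=(1,b,p)$. The point $[0,0,1]$ has link $Q$. The only other possible singular point is $[0,1,0]$, whose group is cyclic of order $|b|<p$.

The action of $e^{it}$ is covered by the path
\begin{equation}\label{eq:lift}
t\longmapsto\prod_{j=1}^3\Big(\cos\frac{w_jt}2+e_{2j-1}e_{2j}\sin\frac{w_jt}2\Big)\in\Spin(6).
\end{equation}
If $1+b+p$ is even, this path closes up at $t=2\pi$. The circle action then lifts to the spin structure of $S^5$, so $Z_b$ is spin. The value of \eqref{eq:lift} at $t=2\pi/p$ lies in $\Spin(4)$, and it is the lift of the generator of $\Gamma$ that describes the induced spin structure on $Q$.

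If $p$ is odd, then $Q$ has a single spin structure, and one choice of $b$ makes $1+b+p$ even. If $p$ is even, then $Q$ has two spin structures, and both choices of $b$ make $1+b+p$ even. Their values of \eqref{eq:lift} at $t=2\pi/p$ differ by a sign, so both spin structures occur. Finally, if $|b|>1$, we remove $[0,1,0]$ by a sum with an orbifold given by the induction hypothesis.

\smallskip
\emph{Case 2: $\Gamma$ is not cyclic.} Let $m$ be the number of scalar matrices in $\Gamma$, and let $\bar\Gamma\subset SO(3)$ be the group by which $\Gamma$ acts on $\mathbf{CP}^1$. If $\bar\Gamma$ were cyclic, then $\Gamma$ would be abelian, and hence cyclic because it acts freely on $S^3$. So $\bar\Gamma$ is not cyclic. The quotient $\mathbf{CP}^1/\bar\Gamma$ is then a sphere with three cone points, at least one of which has order two.

Let $Z$ be the quotient of $S^5\subset\CC^2\times\CC$ by the group of transformations
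\[
(z,v)\longmapsto(\tau\gamma z,\tau^mv),\qquad\gamma\in\Gamma,\quad\tau\in S^1.
\]
The transformations with $\tau^m=1$ form $\Gamma$ itself. Hence the open set $\{v\neq0\}\subset Z$ is a copy of $\CC^2/\Gamma$. Its complement is $\Sigma=\mathbf{CP}^1/\bar\Gamma$. The stabilizer of $(z,0)$ is isomorphic to the cyclic group $\bar\Gamma_{[z]}$. It acts faithfully on $T_{[z]}\mathbf{CP}^1$. It also acts faithfully on the $v$-axis, since $\Gamma$ acts freely on $S^3$. Thus $Z$ has exactly three further singular points, which are isolated and have cyclic groups. One of them is modelled on $\CC^2/\{\pm1\}$.

The given spin structure on $Q$ defines one on $Z\setminus\Sigma$. It extends across $\Sigma$ near a regular point exactly when it extends over a small normal disc there. This condition is locally constant on the regular part of $\Sigma$, which is connected. So it is enough to check it near the point of order two.

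The link of that point is $\mathbf{RP}^3$, and it meets $\Sigma$ in a projective line. The complement of the line is an open solid torus, and restriction to it is an isomorphism on $H^1(\,\cdot\,;\ZZ_2)$. Every spin structure on this solid torus therefore extends over $\mathbf{RP}^3$. Hence our spin structure extends over $Z$. We remove the three cyclic points by sums, using Case 1.
\end{proof}

\subsection{Replacing the singular region}

The next lemma refines Kazaras's oriented fillings \cite[Theorem B]{Kaz} in two ways. The filling is spin, and its bordism class relative to the boundary is prescribed. Fix a spin structure on the tubular neighbourhood $U$.

\begin{lemma}[Spin fillings]\label{lem:fill}
Let $D\subset U^\circ$ be a compact smooth domain, and let $g_Y$ be a PSC metric on $Y=\partial D$. Then there exist:
\begin{enumerate}
\item a compact spin $4$-manifold $D'$ with a collared PSC metric and boundary $(Y,g_Y)$;
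\item a compact spin $5$-manifold $V$ with $\partial V=D\cup(Y\times[0,1])\cup -D'$, which induces the given spin structure on $D$, and each component of which meets $D$;
\item a map $V\to U$ that restricts to the inclusion on $D$ and to the projection to $Y$ on $Y\times[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: an orbifold filling.} By Perelman's work, each component of $Y$ is a connected sum of spherical space forms and copies of $S^1\times S^2$ (see \cite{Mar}). So $Y$ is diffeomorphic to the boundary of an orbifold $C$ obtained by attaching $1$-handles to finitely many cones $B^4/\Gamma_i$, where $\Gamma_i$ may be trivial. Each cone has a rotationally symmetric collared PSC metric. Attaching $1$-handles preserves the existence of a collared PSC metric \cite{Carr}, so $C$ has one.

By Marques's theorem \cite{Mar}, any two PSC metrics on a closed connected orientable $3$-manifold are joined by a path of PSC metrics, after pulling one back by a diffeomorphism. We change the identification $Y\cong\partial C$ accordingly and add a long cylinder along which this path is traversed. The boundary metric of $C$ is now $g_Y$. We orient $C$ so that $\partial C=Y$.

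Let $C_0$ be $C$ with a small open cone removed about each vertex. It is obtained from $Y\times[0,1]$ by attaching $3$-handles, so $H^2(C_0,Y)=0$ with any coefficients. Consequently the spin structure of $Y$ extends over $C_0$. Since $U$ is homotopy equivalent to a union of points and circles, the inclusion $Y\to U$ also extends over $C_0$. The links have finite fundamental groups, so we may take this extension to be constant on each link.

\smallskip
\emph{Step 2: its index.} Consider the closed spin orbifold $O=D\cup_Y-C$. Since $C$ is homotopy equivalent to a graph,
\[
H_2(O,D;\QQ)\cong H_2(C,Y;\QQ)\cong H^2(C;\QQ)=0.
\]
Hence $H_2(D;\QQ)\to H_2(O;\QQ)$ is onto. The intersection form of $D$ is zero, and that of $O$ is nondegenerate, so $b_2(O)=0$. By Corollary \ref{cor:FF}, every component of $O$ has index zero.

\smallskip
\emph{Step 3: a smooth filling.} Let $D'$ be the sum of $C$, at each singular point, with a matching orbifold from Lemma \ref{lem:cap}. This is a smooth manifold satisfying (1). The map $C_0\to U$ extends to $D'$ by constants on the added pieces. We obtain a closed spin manifold $N=D\cup_Y-D'$ with a map to $U$ that is the inclusion on $D$.

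The manifold $N$ arises from $O$ by sums with PSC orbifolds, which have index zero. So every component of $N$ has index zero, and hence signature zero. The signature is injective on $\Omega_4^{\Spin}$. It is also injective on $\Omega_4^{\Spin}(S^1)\cong\Omega_4^{\Spin}\oplus\Omega_3^{\Spin}$, because $\Omega_3^{\Spin}=0$. Thus each component of $N$ bounds a connected spin manifold over which the map to $U$ extends. Let $V$ be the union of these manifolds. Inserting a collar $Y\times[0,1]$ in $\partial V$ gives (2) and (3).
\end{proof}

\subsection{From a cobordism to a stabilization}

We now recall the surgery argument of Kumar and Sen \cite[Section 3]{KS}, which is related to Kreck's stable classification \cite{Kreck}. They work with a retraction that is a normal map. Ours is only known to respect $w_2$, so we give the proof in that setting.

\begin{lemma}[Stabilization]\label{lem:KS}
Let $W^5$ be a compact connected oriented cobordism from $M$ to a non-empty PSC manifold $M'$. Suppose that there is a retraction $\theta:W\to M$ such that $TW\oplus\theta^*TM$ is spin. Then $M\#^k(S^2\times S^2)$ is PSC for some $k\geq0$.
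\end{lemma}

\begin{proof}
Attaching $1$-handles along $M'$ preserves the hypotheses, so we may assume that $M'$ is connected. Fix a spin structure on $TW\oplus\theta^*TM$.

The map $\theta_*:\pi_1(W)\to\pi_1(M)$ is a surjection of finitely presented groups. Its kernel is therefore normally generated by finitely many disjoint circles in $W^\circ$. After a homotopy relative to $M$, the map $\theta$ is constant near each circle, and our spin structure gives a spin structure on $W$ there. We perform surgery on the circles, using the framings for which these spin structures extend, and we extend $\theta$ by constants. The hypotheses still hold, and now $M\hookrightarrow W$ induces an isomorphism on $\pi_1$.

By handle trading, $W$ then has a handle decomposition relative to $M$ with no handles of index $0$ or $1$ (see \cite{Wall} or \cite[Section 3.2]{KS}). Let $M_2$ be the level just above the $2$-handles. Seen from $M'$, the handles above $M_2$ have index at most $2$. So $M_2$ is obtained from $M'$ by adding copies of $S^4$ and performing surgeries of codimension at least $3$. Hence $M_2$ is PSC.

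The attaching circles of the $2$-handles are null-homotopic in $M$, since $\pi_1(M)\to\pi_1(W)$ is injective. Homotopic links in a $4$-manifold are isotopic, so these circles form a trivial link. Therefore
\[
M_2\cong M\#^{k_1}(S^2\times S^2)\#^{k_2}(S^2\tilde\times S^2),
\]
where $S^2\tilde\times S^2$ is the non-trivial $S^2$-bundle over $S^2$.

Suppose $k_2>0$. Then $w_2(W)=\theta^*w_2(M)$ is non-zero on a sphere in $W$, so $w_2(M)$ is non-zero on a spherical class of $M$. Sweeping a small circle across this class gives, by general position, a loop of embedded circles. This loop exchanges the two framings of the circle, because $w_2$ is non-zero on the torus it traces out. Thus $M\#(S^2\tilde\times S^2)\cong M\#(S^2\times S^2)$. In every case $M_2\cong M\#^{k_1+k_2}(S^2\times S^2)$.
\end{proof}

\begin{proposition}\label{prop:stable}
If $M$ has a PSC splitting, then $M\#^k(S^2\times S^2)$ is PSC for some $k\geq0$.
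\end{proposition}

\begin{proof}
Let $M=\Omega\cup_YD$ be the splitting, and let $g_Y$ be the boundary metric of a collared PSC metric on $\Omega$. Then $g_Y$ is PSC. Take $D'$ and $V$ from Lemma \ref{lem:fill}. The manifold $M'=\Omega\cup_YD'$ is PSC, and
\[
W=(\Omega\times[0,1])\cup_{Y\times[0,1]}V
\]
is a connected oriented cobordism from $M$ to $M'$. The projection $\Omega\times[0,1]\to\Omega$ and the map $V\to U\subset M$ together define a retraction $\theta:W\to M$.

The diagonal $SO(4)\to SO(8)$ lifts to $\Spin(8)$. So $TM\oplus TM$ has a canonical spin structure, and over $U$ it is the sum of two copies of the spin structure of $U$. This gives a spin structure on $TW\oplus\theta^*TM$ over $\Omega\times[0,1]$. Over $V$, we take the sum of the spin structure of $V$ and the pull-back of that of $U$. The two agree over $Y\times[0,1]$, so $TW\oplus\theta^*TM$ is spin. Now apply Lemma \ref{lem:KS}.
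\end{proof}

\section{The Seiberg-Witten equations on a PSC splitting}\label{sec:sw}

\subsection{Background}

We refer to \cite{Wit,Mor} for the following facts. Given a spin$^c$ structure $\mathfrak s$, a metric $g$ and a real self-dual $2$-form $\eta$, the Seiberg-Witten equations are
\begin{equation}\label{eq:SW}
\mathcal D_A\psi=0,\qquad iF_A^+=q(\psi)+\eta.
\end{equation}
Here $[iF_A]=2\pi c_1(\mathfrak s)$, and $q(\psi)$ is a self-dual form with $|q(\psi)|=|\psi|^2/\sqrt8$. By the Weitzenb\"ock formula there is a universal constant $c_0$ such that every solution satisfies
\begin{equation}\label{eq:weitz}
2\Delta|\psi|^2\geq\big(R_g-c_0|\eta|\big)|\psi|^2+|\psi|^4.
\end{equation}

If $b_2^+\geq2$ and the invariant of $\mathfrak s$ is non-zero, then \eqref{eq:SW} has a solution for every pair $(g,\eta)$.

If $b_2^+=1$, choose one component of $\{a\in H^2(M;\RR):a^2>0\}$ and call it the forward cone. Let $\omega_g$ be a self-dual harmonic form whose class lies in this cone. The pair $(g,\eta)$ is in the \emph{negative chamber} if
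\[
2\pi c_1(\mathfrak s)\cdot[\omega_g]-\int_M\eta\wedge\omega_g<0.
\]
If the invariant of $\mathfrak s$ in this chamber is non-zero, then \eqref{eq:SW} has a solution for every pair in the chamber.

\subsection{Stretching the neck}

\begin{proposition}\label{prop:neck}
Suppose that $M$ has a PSC splitting and $b_2^+(M)\geq1$. Then there are smooth metrics $g_j$ on $M$, self-dual harmonic forms $\omega_j$ for $g_j$, and a $2$-form $\eta$ that is self-dual for every $g_j$, with the following properties.
\begin{enumerate}
\item The classes $[\omega_j]$ converge to a class $a$ with $a^2=1$, and $\int_M\eta\wedge\omega_j$ converges to a number $\kappa>0$.
\item Let $\mathfrak s$ be a spin$^c$ structure, and let $\tau\in[-1,1]$ satisfy $2\pi c_1(\mathfrak s)\cdot a\neq\tau\kappa$. Then for all large $j$, the equations \eqref{eq:SW} for $(\mathfrak s,g_j,\tau\eta)$ have no solution.
\end{enumerate}
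\end{proposition}

\begin{proof}
Let $M=\Omega\cup_YD$ with $D\subset U^\circ$. Fix a collared metric on $\Omega$ with $R\geq2\varepsilon>0$, and any collared metric on $D$ with the same boundary metric. For $T\geq1$, let $g_T$ be the resulting metric on
\[
D\cup(Y\times[0,T])\cup\Omega.
\]
We identify this manifold with $M$ by compressing the neck into a collar of $Y$ inside $U$. Extend the neck coordinate $t$ by $0$ on $D$ and by $T$ on $\Omega$. Note that $R\geq2\varepsilon$ on the neck as well.

\smallskip
\emph{Step 1: the harmonic forms.} Choose a self-dual harmonic form $\omega_T$ of unit $L^2$-norm, so that $[\omega_T]^2=1$. By interior elliptic estimates, there is a sequence $T_j\to\infty$ along which these forms converge smoothly on $\Omega$, and on compact subsets of $\widehat D=D\cup(Y\times[0,\infty))$. Write $g_j$ and $\omega_j$ for the terms of this sequence, and $\omega_\Omega$ and $\omega_D$ for the two limits.

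The form $\omega_D$ is closed, coclosed and square integrable. By \cite[Proposition 4.9]{APS}, the space of such $2$-forms on $\widehat D$ is isomorphic to the image of $H^2(D,Y;\RR)\to H^2(D;\RR)$. This image is zero, because the intersection form of $D$ vanishes. Hence $\omega_D=0$.

By general position, every class in $H_2(M;\RR)$ is represented by a cycle in $M\setminus U\subset\Omega$. The periods of $\omega_j$ therefore converge to those of $\omega_\Omega$ on such cycles. So $[\omega_j]$ converges to a class $a$, and $a^2=1$. In particular $\omega_\Omega$ is not identically zero on $M\setminus U$.

Set $\eta=\phi\,\omega_\Omega$. Here $\phi\geq0$ is smooth, supported in $M\setminus U$, and chosen so that $\eta\not\equiv0$ and $c_0|\eta|\leq\varepsilon$. Then (1) holds with $\kappa=\int\phi|\omega_\Omega|^2$.

\smallskip
\emph{Step 2: decay of the spinor.} Let $(A,\psi)$ solve \eqref{eq:SW} for $(\mathfrak s,g_T,\tau\eta)$, and put $f=|\psi|^2$. Evaluating \eqref{eq:weitz} at a maximum of $f$ gives $f\leq C_1$, where $C_1>0$ depends only on the metric of $D$. Outside $D$, it gives $2\Delta f\geq\varepsilon f$.

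Let $\lambda=\sqrt{\varepsilon/2}$, and on $M\setminus D^\circ$ consider
\[
\beta=C_1\frac{\cosh\lambda(T-t)}{\cosh\lambda T}.
\]
This function is $C^{1,1}$, equals $C_1$ on $\partial D$, and satisfies $2\Delta\beta\leq\varepsilon\beta$ weakly. The maximum principle gives $f\leq\beta$ there. Hence
\begin{equation}\label{eq:decay}
|\psi|^2\leq2C_1e^{-\lambda t}\qquad\text{on }M.
\end{equation}

\smallskip
\emph{Step 3: the pairing.} Suppose that there are solutions $(A_j,\psi_j)$ for infinitely many $j$. Fix $s>0$. By \eqref{eq:decay} and the Cauchy-Schwarz inequality, for $T_j>s$ we have
\[
\int_M|\psi_j|^2|\omega_j|\leq C_1\int_{\{t\leq s\}}|\omega_j|+C_2e^{-\lambda s},
\]
where $C_2$ is independent of $j$ and $s$. The first term on the right tends to zero as $j\to\infty$, because $\omega_D=0$. Since $s$ is arbitrary, the left side tends to zero. Wedging the second equation in \eqref{eq:SW} with $\omega_j$ and integrating, we find
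\[
2\pi c_1(\mathfrak s)\cdot[\omega_j]-\tau\int_M\eta\wedge\omega_j=\int_Mq(\psi_j)\wedge\omega_j\longrightarrow0.
\]
Thus $2\pi c_1(\mathfrak s)\cdot a=\tau\kappa$, which proves (2).
\end{proof}

\section{Schoen's conjecture in dimension $4$}\label{sec:main}

Suppose that $M$ has an $L^\infty$-metric with $R_g\geq0$ that is not Ricci-flat. By Lemmas \ref{lem:perturb} and \ref{lem:blowup} and Proposition \ref{prop:split}, $M$ has a PSC splitting. For each theorem it is therefore enough to show that a PSC splitting contradicts the hypotheses.

\subsection{General case}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Proposition \ref{prop:stable}, a PSC splitting would make some $M\#^k(S^2\times S^2)$ PSC. This is excluded by assumption.
\end{proof}

\subsection{Simply connected case}

Here we pass from stabilization to homeomorphism as in \cite[Section 4.2]{KS}.

\begin{proof}[Proof of Theorem \ref{thmA}]
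Suppose that $M$ has a PSC splitting. We show that $M$ is PSC up to homeomorphism.

If $M$ is not spin, its intersection form is odd. It is diagonal, by the classification of indefinite forms or, in the definite case, by Donaldson's theorem \cite{Don}. By Freedman's theorem \cite{Fre}, $M$ is homeomorphic to a connected sum of copies of $\cp$ and $\cpbar$, which is PSC.

If $M$ is spin, then by Proposition \ref{prop:stable} some $M\#^k(S^2\times S^2)$ is spin and PSC. Its signature, which equals $\sigma(M)$, vanishes by Lichnerowicz's theorem. An even unimodular form of signature zero is a sum of hyperbolic planes. By Freedman's theorem, $M$ is homeomorphic to $S^4$ or to a connected sum of copies of $S^2\times S^2$. These are PSC.
\end{proof}

\subsection{Seiberg-Witten and symplectic cases}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $M$ is not PSC but has a PSC splitting. In the symplectic case, we use the symplectic orientation. Take $g_j$, $\omega_j$, $\eta$, $a$ and $\kappa$ from Proposition \ref{prop:neck}.

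(1) Let $\mathfrak s$ have non-zero invariant. Since $\kappa>0$, we can choose $\tau\in\{0,1\}$ with $2\pi c_1(\mathfrak s)\cdot a\neq\tau\kappa$. For large $j$, the equations for $(\mathfrak s,g_j,\tau\eta)$ have no solution. This is a contradiction.

(2) Let $K$ be the canonical class of the symplectic form. Let $\mathfrak s$ be the canonical spin$^c$ structure, so that $c_1(\mathfrak s)=-K$. If $b_2^+\geq2$, the invariant of $\mathfrak s$ is $\pm1$ by Taubes's theorem \cite{Tau1}, and (1) applies.

Now let $b_2^+=1$, and take the forward cone to contain the symplectic class. In this case Taubes's theorem says that the invariant of $\mathfrak s$ in the negative chamber is $\pm1$ \cite{Tau1,Tau2}. We adapt the argument used for smooth metrics in \cite{Liu,LeB}. Replacing $(\omega_j,\eta)$ by $(-\omega_j,-\eta)$ if necessary, we may assume that $a$ is in the forward cone.

Write $M$ as a symplectic blow-up of a minimal symplectic manifold $(X,\omega_X)$, with exceptional classes $E_1,\dots,E_m$. Then $K=K_X+\sum E_i$, and $[\omega_X]$ lies in the forward cone. The manifold $X$ is neither $\cp$ nor an $S^2$-bundle over a surface, since otherwise $M$ would be PSC. By Liu's theorems \cite{Liu}, every other minimal symplectic manifold with $b_2^+=1$ satisfies
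\[
K_X^2\geq0\qquad\text{and}\qquad K_X\cdot[\omega_X]\geq0.
\]
So $K_X$ lies in the closure of the forward cone, and hence $K_X\cdot a\geq0$.

Complex conjugation on a $\cpbar$ summand gives an orientation preserving diffeomorphism of $M$ that acts on cohomology as the reflection in $E_i$. It fixes $K_X$ and preserves the forward cone. Pulling back the symplectic form by a product of these diffeomorphisms, we may assume that $E_i\cdot a\geq0$ for all $i$. Then $K\cdot a\geq0$, and therefore
\[
2\pi c_1(\mathfrak s)\cdot a-\kappa<0.
\]
By part (1) of Proposition \ref{prop:neck}, the pair $(g_j,\eta)$ lies in the negative chamber for large $j$, so the equations have a solution. By part (2), they have none. This contradiction completes the proof.
\end{proof}

\begin{remark}
The $L^\infty$ condition was used only to reach the hypothesis of Proposition \ref{prop:split}. So if $M$ is not PSC and is covered by one of Theorems \ref{thmA}, \ref{thmB} or \ref{thmC}, then the complement of finitely many points and circles in $M$ has no complete metric of uniformly positive scalar curvature.
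\end{remark}

\end{document}
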